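\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,a4wide,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Pro-$p$ Tarski monsters acting on rooted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
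\subjclass[2020]{Primary 20E18, 20E08; Secondary 20E07, 20D15}
\keywords{Noetherian pro-$p$ groups, rooted trees, just infinite groups, Hausdorff dimension}

\begin{abstract}
For every prime $p$ we construct a finitely generated pro-$p$ group of infinite rank in which every non-trivial closed subgroup is either open or isomorphic to $\Zp$. Thus a Noetherian pro-$p$ group need not be $p$-adic analytic, which answers a question of Lubotzky and Mann. The group is hereditarily just infinite and acts on the $p$-ary rooted tree with positive Hausdorff dimension. It follows that positive dimension neither forces a non-abelian free pro-$p$ subgroup nor forces a just infinite group to be branch. We also show that a finite Hausdorff spectrum does not imply analyticity. This settles problems of Ab\'ert and Vir\'ag, of Boston, and of Barnea and Shalev.
\end{abstract}

\maketitle

\section*{Introduction}

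The standard examples of large groups acting on a rooted tree are branch groups \cite{BGS03}. Their size comes from the rigid stabilizers, which place a large direct product inside every level stabilizer. For instance, Skipper \cite{Ski17} computes the rigid stabilizers of a family of generalizations of the Hanoi towers group. She deduces that these groups are just infinite and that their closures have Hausdorff dimension close to $1$. It is natural to ask how much of this structure is forced by size alone.

Let $W_p$ be the infinitely iterated wreath product of cyclic groups of order $p$, acting on the $p$-ary tree. Motivated by Galois representations, Boston \cite{Bos00} conjectured that a just infinite pro-$p$ group is branch if and only if it embeds in $W_p$ with positive Hausdorff dimension. Fari\~na-Asategui \cite{FA25} found branch groups with no such embedding. Our concern is the opposite implication, from size to structure. In the same spirit, Ab\'ert and Vir\'ag \cite{AV05} showed that closed subgroups of $W_p$ of dimension $1$ contain non-abelian free pro-$p$ subgroups, and raised the problem of whether positive dimension is enough.

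Behind these problems is an older one: must a large pro-$p$ group have large subgroups of infinite index at all? The \emph{rank} of a pro-$p$ group is the supremum of the minimal numbers of generators of its closed subgroups. It is finite exactly when the group is $p$-adic analytic \cite{DDMS99}. The group is \emph{Noetherian} if all its closed subgroups are finitely generated. Lubotzky and Mann \cite{LM87} asked whether every Noetherian pro-$p$ group has finite rank; see also \cite{Sha00}. Among discrete groups, Ol'shanskii \cite{Ols79} constructed a non-abelian group whose non-trivial proper subgroups are all infinite cyclic. The closest earlier results in the residually finite setting that we know of are due to Ershov and Jaikin-Zapirain \cite{EJ13}. They built infinite torsion groups whose finitely generated subgroups are finite or of finite index, as well as new hereditarily just infinite pro-$p$ groups.

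Our main result is a pro-$p$ version of Ol'shanskii's example.

\begin{theorem*}[\ref{thm:main}]
For every prime $p$ there is a finitely generated pro-$p$ group $G$ of infinite rank in which every non-trivial closed subgroup is either open or isomorphic to $\Zp$.
\end{theorem*}

\begin{corollary*}[\ref{cor:noeth}]
The group $G$ is Noetherian but not $p$-adic analytic. It has no non-abelian free pro-$p$ subgroup.
\end{corollary*}

The same group gives negative answers to the problem of Ab\'ert and Vir\'ag and to the remaining implication in Boston's conjecture.

\begin{theorem*}[\ref{thm:hji}, \ref{thm:haus}]
The group $G$ is hereditarily just infinite and is not a branch group. It embeds in $W_p$ as a closed subgroup of positive Hausdorff dimension which acts freely on the boundary of the tree.
\end{theorem*}

Barnea and Shalev \cite{BS97} asked whether a finitely generated pro-$p$ group must be analytic if its Hausdorff spectrum with respect to the $p$-power filtration is finite. This also fails.

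\begin{theorem*}[\ref{thm:spec}]
The Hausdorff spectrum of $G$ with respect to the $p$-power filtration is $\{0,1\}$.
\end{theorem*}

The construction starts from a group defined by a local rule at each vertex of a tree, as the closure of a regular branch group is. The rule is encoded in one finite $p$-group $E$. It is chosen so that two elements which act independently at a vertex generate a large group further down. We then twist the rule, so that the action at each deep vertex depends on the action at distant, much higher vertices. The twisting removes all rigid stabilizers and carries largeness from one part of the tree to every other part. It does not change the quotients of nearby terms of the level filtration, so commutator arguments for branch groups remain available there.

Two of the tools are borrowed. Commutators of elements whose supports meet in a single vertex are standard in the theory of branch groups \cite{BGS03}, \cite{Gri00}, \cite{Ski17}. The group $E$ relies on the theorem of Lazard and Leibman on polynomial maps. We also note that Wilson \cite{Wil10} obtained hereditarily just infinite profinite groups, which are not pro-$p$, by twisting iterated wreath products in a different way.

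Section \ref{sec:finite} constructs $E$ and Section \ref{sec:G} constructs $G$. The closed subgroups of $G$ are determined in Section \ref{sec:subgroups}. Section \ref{sec:haus} treats just infiniteness and Hausdorff dimension.

\subsection*{Notation}
Vector spaces are over $\F$ and logarithms are to base $p$. We write $[g,h]=g^{-1}h^{-1}gh$, and $H'$, $H^{(i)}$, $\gamma_i(H)$ for the derived subgroup and the terms of the derived and lower central series. Groups act on the left. If $T$ acts on a set $X$, then $L\wr T$ consists of the pairs $(f,t)$ with $f\colon X\to L$ and $t\in T$, multiplied by $(f,t)(f',t')=((f\circ t')f',tt')$. We call $t$ the \emph{root} of $(f,t)$ and $f(x)$ its \emph{value} at $x$. For a function $f$ from a vector space to a group, $\partial_tf(x)=f(x+t)f(x)^{-1}$ is its \emph{derivative} in the direction $t$. We often use Frattini's argument: a closed subgroup of a pro-$p$ group $L$ which surjects onto $L/\overline{L'}$ is equal to $L$.

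\section{The finite groups}\label{sec:finite}

Fix a prime $p$ and put
\[e=200p,\qquad c=4000,\qquad k=(e+1)b,\qquad s=k/4,\]
where $b$ is a multiple of $4$ which is sufficiently large in terms of $p$. Fix vector spaces $A=A_0\oplus\dots\oplus A_e$, $C$ and $Q$ with
\[\dim A_i=b,\qquad \dim A=k,\qquad \dim C=100k,\qquad \dim Q=k^{e+4}.\]
Let $I$ be a set whose size is the least power of $p$ exceeding $100p^4k$.

\subsection{Powers and commutators}
In this subsection $T$ is a vector space with a fixed basis and $k\le\dim T\le 200k$, and $T^0\le T$ is a subspace of dimension at least $4$. Fix a $4$-dimensional space $\cQ$ of linear forms on $T$ whose non-zero members are non-zero on $T^0$.

\begin{lemma}\label{lem:random}
There are linear maps $h_i\colon T\to A$, bilinear maps $\beta_i\colon T\times T\to A$ and forms $q_i\in\cQ\setminus\{0\}$, for $i\in I$, such that the maps
\[\sigma_i(t)=h_i(t)+\tbinom p2\beta_i(t,t),\qquad \omega_i(t,t')=\beta_i(t,t')-\beta_i(t',t)\]
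have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $t_1,\dots,t_d$ are linearly independent, $d<s$ and $0\ne q\in\cQ$, then for some $i$ with $q_i=q$ the vectors $\sigma_i(t_m)$ and $\omega_i(t_m,t_n)$ span a space of dimension at least $\min\{s,d(d+1)/2\}$.
\item If $t_1,\dots,t_{s-2},t'_1,\dots,t'_{s-2}$ are linearly independent and $i,i'\in I$, then the vectors $(\omega_i(t_m,t_n),\omega_{i'}(t'_m,t'_n))$ span a subspace of codimension at most $c$ in $A^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $100k$ pairs $(h,\beta)$ independently and uniformly at random. Combine each pair with each non-zero $q\in\cQ$, and index the triples by $I$, allowing repetitions.

For a fixed tuple in (a) and one random pair, the vectors $\sigma(t_m)$ and $\omega(t_m,t_n)$ with $m<n$ are independent uniform elements of $A$. Their span is too small with probability at most $p^{s-k}$. There are at most $p^{50k^2}$ tuples, so (a) fails with probability at most $p^{50k^2-75k^2}$.

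For a fixed tuple and fixed $i,i'$ in (b), the vectors with $m<n$ are independent uniform elements of $A^2$. The probability that some $c+1$ linearly independent forms vanish on all of them is at most
\[p^{(c+1)\left(2k-\binom{s-2}2\right)}\le p^{-(c+1)k^2/40}.\]
There are at most $|I|^2p^{100k^2}$ choices of the tuple and the indices, and $(c+1)/40>100$. So for large $k$ both properties hold with positive probability.
\end{proof}

For $t,x\in T$ let $\epsilon(t,x)\in T$ be the vector of carries. A coordinate of $\epsilon(t,x)$ is $1$ if the corresponding coordinates of $t$ and $x$, represented in $\{0,\dots,p-1\}$, have sum at least $p$, and it is $0$ otherwise. Let $T$ act on $I\times T$ by translating the second factor.

\begin{definition}
Let $D(T)$ be the set of elements $(f,t)\in A\wr T$ of the form
\[f(i,x)=h_i(\epsilon(t,x))+\beta_i(t,x)+q_i(x)a_i+z_i,\qquad a_i,z_i\in A.\]
\end{definition}

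\begin{lemma}\label{lem:D}
The set $D(T)$ is a group, and $(f,t)\mapsto((a_i)_i,t)$ is an epimorphism onto $A^I\times T$. Its kernel is central and is generated by commutators of elements with roots in $T^0$. If $g,g'\in D(T)$ have roots $t,t'\in\ker q_i$, then on $\{i\}\times T$ the elements $g^p$ and $[g,g']$ take the constant values $\sigma_i(t)$ and $\omega_i(t,t')$.
\end{lemma}

\begin{proof}
The function $\phi=h_i\circ\epsilon+\beta_i$ satisfies the cocycle identity
\[\phi(t,x+t')+\phi(t',x)=\phi(t+t',x)+\phi(t,t').\]
This gives the first assertion. The kernel consists of the functions which are constant on each $\{i\}\times T$, so it is central. If $g,g'$ have images $((a_i),t)$ and $((a_i'),t')$, the same identity shows that $[g,g']$ has the value
\[\omega_i(t,t')+q_i(t')a_i-q_i(t)a_i'\]
on $\{i\}\times T$. The commutators with $t=0$ and $t'\in T^0$ therefore generate the kernel. Finally, the value of $g^p$ at $(i,x)$ is $\sum_{n=0}^{p-1}f(i,x+nt)$. Since $\sum_{n=0}^{p-1}\epsilon(t,x+nt)=t$, this equals $\sigma_i(t)$ when $q_i(t)=0$.
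\end{proof}

\begin{definition}
Let $r\in\{1,2\}$. A subspace of $T^r$ is \emph{wide} if it contains $s$ vectors whose $rs$ components are linearly independent in $T$.
\end{definition}

A subspace of $T$ is wide exactly when it has dimension at least $s$. A subspace of $T^2$ of dimension at least $\dim T+2s$ is wide, since it meets both $T\times0$ and $0\times T$ in dimension at least $2s$.

\begin{proposition}\label{prop:D}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $g\in D(T)$ has non-zero root, then $g^p$ is a non-zero constant on some $\{i\}\times T$.
\item Suppose that the roots of $L\le D(T)$ form a space of dimension $d$, where $2\le d<s$. Then at some point of $I\times T$, the values of the elements of $L$ with root $0$ form a space of dimension greater than $d$.
\item Suppose that the roots of $L\le D(T)^r$ form a wide subspace. Then at every point of $(I\times T)^r$, the values of the elements of $L'$ form a subspace of codimension at most $c$ in $A^r$.
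\end{enumerate}
\end{proposition}

\begin{proof}
If the space of roots has dimension $d\le3$, some non-zero $q\in\cQ$ vanishes on it. Apply Lemma \ref{lem:random}(a) and Lemma \ref{lem:D} to a basis. This proves (a), and also (b) for $d=2,3$. If $d\geq4$, take any non-zero $q\in\cQ$ and $d-1$ linearly independent roots in its kernel, and note that $\min\{s,d(d-1)/2\}>d$.

For (c) with $r=2$, let $i,i'$ be the indices of the two points. In the span of the $s$ vectors witnessing wideness, choose $s-2$ linearly independent vectors in $\ker q_i\times\ker q_{i'}$. Their components are still linearly independent, so Lemma \ref{lem:random}(b) and Lemma \ref{lem:D} apply. For $r=1$, complete $s-2$ linearly independent roots in $\ker q_i$ to a tuple as in Lemma \ref{lem:random}(b) and project to the first factor.
\end{proof}

\subsection{A metabelian group}
Let $W=\F^k$ and $T_2=W^4\times A\times A$, with points written $(w_1,w_2,w_3,w_4,a',a)$. We call $a$ the \emph{$A$-component} of the point, and let $T_2^0$ be the subspace $a=0$. Put $X_2=I\times T_2$.

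Since $p^k>\dim Q$, there is a function $\psi\colon W\to Q$ with $\psi(0)=0$ whose image spans $Q$. For $i\in I$ define $F_i,F_i'\colon X_2\to Q$ by
\[F_i(i,w_1,0,0,0,0,a)=\psi(w_1),\qquad F_i'(i,0,0,w_3,0,a,a)=\psi(w_3),\]
and let them vanish at all other points. Let $\cM$ be the $\F[T_2]$-module generated by these $2|I|$ functions. Define
\[B=\{(F+f,t)\mid F\in\cM,\ (f,t)\in D(T_2)\}\le (Q\times A)\wr T_2.\]
Let $B^0$ be the subgroup of elements with root in $T_2^0$, and write $B_j=\gamma_j(B)$. The exponent of $B$ divides $p^2$.

\begin{lemma}\label{lem:B}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item $B_j=\gamma_j(B^0)$ for all $j\ge2$.
\item $B/B_2=V\times A$, where $V=B^0/B_2$ is a vector space of dimension $O(k^2)$ and the second factor records the $A$-component of the root.
\item For $x\in X_2$ and $u,u'\in\psi(W)$ there are $F,F'\in\cM\cap B_k$ with $F(x)=u$ and $F'(x)=u'$ whose supports have no common point other than $x$.
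\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ and $\Delta_0$ be the augmentation ideals of $T_2$ and $T_2^0$. Each $F_i$ and each $F_i'$ is invariant under some complement of $T_2^0$, so $\Delta^j\cM=\Delta_0^j\cM$ for all $j$. Together with Lemma \ref{lem:D}, this shows that for both $B$ and $B^0$ we have $\gamma_2=\Delta\cM\times A^I$ and $\gamma_j=\Delta^{j-1}\cM$ for $j\ge3$. Thus
\[B/B_2=(\cM/\Delta\cM)\times A^I\times T_2^0\times A,\]
and $\dim V\le 2|I|+k|I|+5k$. This proves (a) and (b).

By translation it suffices to prove (c) for $x=(i,0)$. Let $u=\psi(w)$. Sum $F_i$ over all translations in the variable $w_2$, and then take the derivative in the variable $w_1$ in the direction $w$. The resulting function $F$ has $F(x)=u$ and is supported where $w_3=w_4=0$ and $a'=0$. The sum of all elements of $W$ lies in the $(p-1)k$-th power of the augmentation ideal of $W$, so $F\in B_k$. In the same way $F_i'$ gives a function $F'$ supported where $w_1=w_2=0$ and $a'=a$. These two subspaces meet only in $0$.
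\end{proof}

\subsection{Polynomial maps}
Let $T_1=T_1^0\times A\times C$, where $T_1^0=\F^e$, and put $X_1=I\times T_1$. Choose a basis of $T_1$ adapted to this decomposition and to the summands $A_i$. Let $\cP_d$ be the space of polynomial functions $T_1\to\F$ of degree at most $d$. These are exactly the functions whose derivatives of order $d+1$ all vanish. The monomials of degree at most $d$ with all exponents less than $p$ form a basis of $\cP_d$, and we only consider such monomials.

Call $A_0\oplus A_1,A_2,\dots,A_e$ the first, second, \dots, $e$-th \emph{block}. A monomial of degree $e$ is \emph{exceptional} if it has one variable from each block. Let $\cS\le\cP_e$ be spanned by the non-exceptional monomials. It contains $\cP_{e-1}$ and so is invariant under translations.

\begin{lemma}\label{lem:monomials}
For $j\ge2$, every monomial of degree at most $je$ is a product of $j$ monomials from $\cS$.
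\end{lemma}

\begin{proof}
List the variables of the monomial with multiplicity, block by block, followed by those in no block. Append $1$'s until the list has length $je$, and cut it into $j$ consecutive pieces of length $e$. Suppose that one piece is exceptional. Then no other piece has a variable from the second or third block. Exchange its variable from the second block with any entry of another piece. Now every piece misses the second or the third block.
\end{proof}

We use the following result; see \cite[\S1.6]{Tao12} for a proof in this form.

\begin{theorem*}[Lazard \cite{Laz54}, Leibman \cite{Lei02}]
Let $T$ be an abelian group and let $L=L_0\ge L_1\ge\dots\ge L_n=1$ be groups with $[L_i,L_j]\le L_{i+j}$, where $L_i=1$ for $i>n$. The maps $T\to L$ whose derivatives of order $d$ take values in $L_d$, for every $d$, form a group under pointwise multiplication.
\end{theorem*}

Let $R$ be this group of maps $T_1\to B$ for the filtration $L_0=B$ and $L_d=B_{\lceil d/e\rceil}$, $d\ge1$. It is invariant under translations. Let $R_j$ consist of the maps in $R$ with values in $B_j$. Reduction modulo $B_{j+1}$ gives an embedding
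\begin{equation}\label{eq:layers}
R_j/R_{j+1}\hookrightarrow\cP_{je}\otimes(B_j/B_{j+1}).
\end{equation}
Let $R^0\le R$ be the preimage of $\cS\otimes V$ under the map with $j=1$.

\begin{proposition}\label{prop:R}
The maps \eqref{eq:layers} are onto. Moreover $R_2=(R^0)'$, and $R_2$ contains every map $T_1\to B_k$.
\end{proposition}

\begin{proof}
Say that a function $T_1\to\mathbb{Z}/p^2$ has \emph{type} $d$ if its derivatives of order $d+1$ are divisible by $p$ and its derivatives of order $d+p$ vanish. A coordinate function, represented in $\{0,\dots,p-1\}$, has type $1$. Indeed, its derivative is a constant minus $p$ times a carry, and a carry has degree at most $p-1$ modulo $p$. By the Leibniz rule, a product of functions of types $d$ and $d'$ has type $d+d'$. So every monomial $\mu\in\cP_e$ lifts to a function $\tilde\mu$ of type $e$. For $y\in B$ we have $y^p\in B_2$ and $y^{p^2}=1$. As $p\le e$, the map $x\mapsto y^{\tilde\mu(x)}$ lies in $R$. Hence \eqref{eq:layers} is onto for $j=1$.

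Let $j\ge2$. The commutator of $j$ elements of $R^0$ with images $\mu_1\otimes v_1,\dots,\mu_j\otimes v_j$ has image $\mu_1\cdots\mu_j\otimes[v_1,\dots,v_j]$ under \eqref{eq:layers}. By Lemma \ref{lem:B}(a) and Lemma \ref{lem:monomials}, these elements span the right-hand side. So \eqref{eq:layers} is onto and $R_j=\gamma_j(R^0)R_{j+1}$, which gives $R_2=(R^0)'$. Finally, for $j\ge k$ we have $je\ge(p-1)\dim T_1$, so $\cP_{je}$ contains all functions. This proves the last assertion.
\end{proof}

\subsection{The group $E$}
Choose a multilinear map $\Theta\colon A_0\times\dots\times A_e\to V$ whose values on $A_0'\times\dots\times A_e'$ span $V$ whenever the subspaces $A_i'\le A_i$ have dimension at least $b/2$. A random multilinear map has this property. Indeed, there are only $p^{O(k^2)}$ choices for the subspaces and a non-zero linear form on $V$, and for each choice the form vanishes on all the values with probability at most $p^{-(b/2)^{e+1}}$. For $t\in T_1$ define $\Theta_t\in\cP_e\otimes V$ by $\Theta_t(x)=\Theta(t_0,x_1,\dots,x_e)$, where a subscript $i$ denotes the component in $A_i$. Put
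\[\bar E=\{(F+f,t)\mid (f,t)\in D(T_1),\ F(i,\cdot)-\Theta_t\in\cS\otimes V\text{ for all }i\in I\}\subseteq (V\times A)\wr T_1.\]
The function $\Theta_t$ depends linearly on $t$, and translations act trivially on $\cP_e/\cP_{e-1}$. So $\bar E$ is a group. The classes of $F(i,\cdot)-\Theta_t$ and the map of Lemma \ref{lem:D} give an epimorphism
\[\bar E\to Q_1\times A\times C,\qquad Q_1=\big((\cS/\cP_{e-1})\otimes V\big)^I\times A^I\times T_1^0,\]
in which the last two factors record the components of the root in $A$ and $C$. Its kernel is $\bar K=(\cP_{e-1}\otimes V)^I\times A^I$.

All functions occurring in $\bar E$ have degree at most $e$. By Proposition \ref{prop:R}, the full preimage $E_1$ of $\bar E$ in $R^I\rtimes T_1$ maps onto $\bar E$, with kernel $R_2^I$. With $X=X_1\times X_2$ we have
\[E_1\le B\wr T_1\le(Q\times A)\wr\Sym(X).\]
Since $\dim Q_1=O(k^{e+3})$, we may identify $Q$ with $Q_1\times Q_2$ for some vector space $Q_2$.

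\begin{definition}
Let $E=E_1\times Q_2$, and let $(\rho,\alpha,\kappa)\colon E\to Q\times A\times C$ be the resulting epimorphism. Let $K\le E_1$ be its kernel, and let $E^0=\ker\alpha\cap\ker\kappa$. Through the projection to $E_1$, an element of $E$ has a root in $T_1$, acts on $X$, and has a value in $Q\times A$ at each point of $X$.
\end{definition}

\begin{proposition}\label{prop:E}
\leavevmode
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $K=(E^0)'$.
\item For $x\in X$ and $u,u'\in\psi(W)$ there are $F,F'\in K\cap Q^X$ with $F(x)=u$ and $F'(x)=u'$ whose supports have no common point other than $x$.
\item Some element of $K$ has no fixed point on $X$.
\item Let $r\in\{1,2\}$ and $L\le E^r$. Suppose that $\kappa(L)=0$ and that $\alpha(L)$ has codimension at most $c$ in $A^r$. Then for each $x\in X^r$, every element of $(Q\times0)^r$ is the value at $x$ of an element of $L$ which fixes $x$.
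\end{enumerate}
\end{proposition}

\begin{proof}
(E1) The group $E^0$ contains $(R^0)^I$, so $(E^0)'$ contains $R_2^I$. It remains to generate $\bar K$ by commutators of elements of $\bar E$ with roots in $T_1^0$. For the factor $A^I$ this is Lemma \ref{lem:D}. A monomial $\mu\in\cP_{e-1}$ misses one of the $e$ coordinates of $T_1^0$, say $z$. Then $z\mu\in\cS$, and its derivative along the corresponding basis vector is $\mu$. This gives the other factor.

(E2) By Proposition \ref{prop:R}, $K$ contains all maps $X_1\to B_k$. Apply Lemma \ref{lem:B}(c) at a single point of $X_1$.

(E3) Take a constant map $X_1\to B^0$ whose value has non-zero root.

(E4) The roots of $L$ form a subspace of codimension at most $c+2e\le b/2$ in $(T_1^0\times A)^r$. Let $A_i'$ consist of the $a\in A_i$ for which some element of $L$ has root $a$ in the first factor, and root $0$ in the second factor if $r=2$. Then $\dim A_i'\ge b/2$. Given $a_i\in A_i'$, choose such elements $g_i\in L$ and form the left-normed commutator $g=[g_0,g_1,\dots,g_e]$.

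We compute the image of $g$ in $\bar E^r$. If $r=2$, its second component is trivial, because elements of $\bar E$ with root $0$ commute. The first component has trivial image in $D(T_1)$, which is nilpotent of class at most $2$. On each $\{i\}\times T_1$ its $V$-part is, up to sign and translation,
\[\partial_{a_1}\partial_{a_2}\cdots\partial_{a_e}F_0-\partial_{a_0}\partial_{a_2}\cdots\partial_{a_e}F_1,\]
where $F_0\in\Theta_{a_0}+\cS\otimes V$ and $F_1\in\cS\otimes V$ are the $V$-parts of $g_0$ and $g_1$. Every monomial in $\cS$ misses a block, so both operators annihilate $\cS$. The expression is therefore the constant $\Theta(a_0,\dots,a_e)$.

The same argument applies to the second factor. Evaluate all these commutators at the point of $X_1^r$ determined by $x$. By the choice of $\Theta$, we obtain elements of $(B^0)^r$ which generate it modulo its derived subgroup $B_2^r$. So they generate $(B^0)^r$. This group contains $\cM^r$, and the functions in $\cM$ take every value in $Q$ at every point of $X_2$.
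\end{proof}

\section{The group $G$}\label{sec:G}

Let $X^*$ be the rooted tree of finite words over $X$. Let $\Pi$ be the set of families $g=(g[v])_{v\in X^*}$ of elements of $E$ such that
\begin{equation}\label{eq:rule}
(\rho,\alpha)(g[vx])\text{ is the value of }g[v]\text{ at }x,\qquad\text{for all }v\in X^*,\ x\in X.
\end{equation}
Such a family acts on the tree by $g(vx)=g(v)\,g[v](x)$. With the product $(gh)[v]=g[h(v)]\,h[v]$, the set $\Pi$ is a pro-$p$ group. Let $\Pi_n$ be the finite quotient which records $g[v]$ for $|v|<n$; it acts on $X^n$.

The rule \eqref{eq:rule} does not constrain $\kappa(g[v])$. We obtain $G$ by prescribing these values. We define groups $G_n\le\Pi_n$ recursively, starting from $G_0=1$.

Suppose that $G_n$ is given, and let $N$ be the kernel of $G_n\to G_{\lfloor\sqrt n\rfloor}$. A \emph{twist} at level $n$ is a choice, for each $G_n$-orbit on $X^n$, of a vertex $w$ in the orbit and a homomorphism $\varphi_w\colon\Stab_{G_n}(w)N\to C$ which vanishes on $N$. Choose representatives for the left cosets of $\Stab_{G_n}(w)N$. For $v=g(w)$ let $r_v$ be the representative of the coset of $g$, and for $h\in G_n$ put
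\[\chi_n(h,v)=\varphi_w(r_{h(v)}^{-1}hr_v).\]
Then $\chi_n(gh,v)=\chi_n(g,h(v))+\chi_n(h,v)$. Moreover $\chi_n$ vanishes on $N\times X^n$, and $\chi_n(\cdot,w)$ agrees with $\varphi_w$ on the stabilizer of $w$. Hence
\[G_{n+1}=\{g\in\Pi_{n+1}\mid g\text{ has image }\bar g\in G_n\text{ and }\kappa(g[v])=\chi_n(\bar g,v)\text{ for all }v\in X^n\}\]
is a group which maps onto $G_n$. An element which fixes a child of $w$ has root $0$ at $w$, and so lies in the kernel of $\varphi_w$.

For any sequence of twists let $G=\varprojlim G_n\le\Pi$, and let $G(n)$ be the kernel of $G\to G_n$. By construction:
\begin{enumerate}[label=(G\arabic*)]
\item $G(n)/G(n+1)=K^{X^n}$ for $n\ge1$.
\item $\kappa(g[v])=0$ whenever $g\in G(\lfloor\sqrt{|v|}\rfloor)$.
\end{enumerate}
Put $\ell=\log|E|$. Each $G(n)/G(n+1)$ embeds in a direct power of $E$. So applying the Frattini subgroup $\ell n$ times to $G$ gives a subgroup of $G(n)$. In particular,
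\begin{equation}\label{eq:derived}
G^{(\ell n)}\le G(n)\qquad\text{and}\qquad G^{p^{\ell n}}\le G(n).
\end{equation}

Call $n$ \emph{quiet} if $\chi_l=0$ for $n\le l\le|X|^{2n}$. For $x\in X^m$ and $M>m$, define
\begin{align*}
N_M(x)&=\{g\in G(m)\mid g[xv]=1\text{ whenever }|xv|<M\},\\
\nu(m,M)&=(1+|X|+\dots+|X|^{M-m-1})\log|K|.
\end{align*}
Note that $gN_M(x)g^{-1}=N_M(g(x))$ for all $g\in G$.

\begin{proposition}\label{prop:twists}
The twists can be chosen so that the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)},start=3]
\item There are infinitely many quiet integers.
\item Suppose that $m\le m'$, that $\Stab_G(u)\le G(m)$ for all $u\in X^{m'}$, and that $\tau\colon X^{m'}\to X^m$ is $G$-equivariant. Then for arbitrarily large $M$ there is an $n$ with $m'\le n\le\nu(m,M)/(99k)$ such that
\[\Stab_G(uv)\le N_M(\tau(u))\qquad\text{for all }u\in X^{m'},\ v\in X^{n-m'}.\]
\end{enumerate}
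\end{proposition}

\begin{proof}
Call a triple $(m,m',\tau)$ as in (G4) a task. For each $m'$ there are finitely many tasks, and they are determined by $G_{m'}$. We proceed in rounds. In each round we carry out, one after another, all tasks which are determined at the start of the round. We then use trivial twists long enough to create a new quiet integer. It remains to carry out a single task, for any sufficiently large $M$.

Suppose that the twists have been chosen at all levels less than $n_0$, where we may assume $n_0>m'$. Take $M>n_0$ and use trivial twists at the levels $n_0,\dots,M^2-1$. The groups $G(m)/N_M(x)$ are now determined. On $G(n_0)$ the values of $\kappa$ vanish at all levels less than $M$. So \eqref{eq:rule} gives
\[\log|G(m):N_M(x)|\le\nu(m,M)+\log|G_{n_0}|.\]
The Frattini series of $G(m)/N_M(x)$ has length at most $\ell M$.

At each level $n\ge M^2$, let $w=uv$ be an orbit representative, with $u\in X^{m'}$. Let $S$ be the image of its stabilizer in $G(m)/N_M(\tau(u))$. If $S=1$, put $\varphi_w=0$. Otherwise consider the last term of the Frattini series which contains $S$, and the image of $S$ in the Frattini quotient of that term. Define $\varphi_w$ by a linear map of maximal rank from this image to $C$. This is allowed because $M\le\sqrt n$.

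When we pass from a vertex to a child, a non-trivial $S$ either falls into the next term of the series or has its order divided by at least $|C|$. So all the groups $S$ are trivial at some level
\[n\le M^2+\ell M+\frac{\nu(m,M)+\log|G_{n_0}|}{100k}.\]
As $\nu(m,M)$ grows exponentially with $M$, this is at most $\nu(m,M)/(99k)$ for large $M$.
\end{proof}

From now on $G$ is a group satisfying (G1)--(G4). Taking $m=m'=0$ in (G4) gives the following.

\begin{corollary}\label{cor:free}
For every $M$, the stabilizers of all sufficiently deep vertices lie in $G(M)$. In particular, $G$ acts freely on the boundary of $X^*$.
\end{corollary}

Although $G$ has no rigid stabilizers, it retains the following substitute for them.

\begin{definition}
Let $\Sigma\subseteq X^n$ and $l\ge n$. A subgroup $J\le\Pi$ \emph{covers level $l$ over $\Sigma$} if for every $w\in\Sigma X^{l-n}$ and every $y\in K$ there is a $g\in J$ which fixes $\Sigma$ pointwise, has $g[w]=y$, and has $g[w']=1$ for all other $w'\in\Sigma X^*$ with $|w'|\le l$.
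\end{definition}

\begin{lemma}\label{lem:cover}
Suppose that $J$ covers level $l$ over $\Sigma$ and that $\kappa(g[w])=0$ for all $g\in J$ and $w\in X^{l+1}$. Then $J'$ covers level $l+1$ over $\Sigma$.
\end{lemma}

\begin{proof}
Let $J_1$ consist of the $g\in J$ which fix $\Sigma$ pointwise and which, for $w\in\Sigma X^*$, satisfy $g[w]=1$ when $|w|<l$ and $g[w]\in K\cap Q^X$ when $|w|=l$. Let $\Omega=\Sigma X^{l+1-n}$. Then $J_1$ fixes $\Omega$ pointwise, and $g\mapsto(g[w])_{w\in\Omega}$ is a homomorphism $J_1\to(E^0)^\Omega$. Let $L$ be its image and put $\tilde L=LK^\Omega$.

Fix $w\in\Omega$, and let $y,y'\in E^0$ satisfy $\rho(y),\rho(y')\in\psi(W)$. By (E2) and \eqref{eq:rule}, $\tilde L$ has two elements with entries $y$ and $y'$ at $w$ whose supports have no other common point. So $\tilde L'$ contains the element with the single entry $[y,y']$ at $w$. Such elements $y$ generate $E^0$, so $\tilde L$ projects onto $E^0$ at $w$. Taking normal closures and using (E1), we get $\tilde L'=K^\Omega$. By Frattini's argument $L=\tilde L$. Thus $J_1'$ maps onto $K^\Omega$. Its elements are trivial at the vertices of $\Sigma X^*$ of level at most $l$, because $K\cap Q^X$ is abelian.
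\end{proof}

\begin{corollary}\label{cor:frattini}
For $n\geq1$ we have $G(n+1)\le\overline{G(n)'}$. The group $G$ is finitely generated and has infinite rank.
\end{corollary}

\begin{proof}
By (G1), (G2) and Lemma \ref{lem:cover}, $G(l+1)\le G(l)'G(l+2)$ for all $l\ge1$. This gives the first assertion. Hence the Frattini subgroup of $G$ is open, and $G$ is finitely generated. The sections $K^{X^n}$ have unbounded rank.
\end{proof}

\section{Closed subgroups}\label{sec:subgroups}

Refine the tree $X^*$ by reading each letter as a letter of $X_1$ followed by a letter of $X_2$. We call the vertices of the refined tree \emph{nodes}, and keep the words vertex and level for $X^*$.

\begin{observation}\label{obs:nodes}
The children of a node $v$ are indexed by $I\times T$, where $T$ is $T_1$ or $T_2$. The stabilizer of $v$ permutes them by translations, through a homomorphism $\theta_v\colon\Stab_G(v)\to T$. By the definitions of $\bar E$ and $B$, it lifts to a homomorphism $\Stab_G(v)\to D(T)$. If $\theta_v(g)=0$, then $g$ fixes every child $v'=v(i,x)$, and the $A$-component of $\theta_{v'}(g)$ is the value at $(i,x)$ of the image of $g$ in $D(T)$. For $T=T_1$ this follows from Lemma \ref{lem:B}(b), and for $T=T_2$ from \eqref{eq:rule}.
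\end{observation}

Let $H\le G$ be closed. For a node $v$, or a pair $v=(v_1,v_2)$ of nodes of equal depth, write $H_v$ for the pointwise stabilizer of $v$ in $H$. In the case of a pair put $\theta_v=(\theta_{v_1},\theta_{v_2})$. We say that $H$ is \emph{wide at} $v$ if $\theta_v(H_v)$ is a wide subspace. Translations act freely, so for every child $v'$ of $v$, or pair of children, we have
\begin{equation}\label{eq:index}
\log|H_v:H_{v'}|=\dim\theta_v(H_v).
\end{equation}

\subsection{Procyclic subgroups}

\begin{proposition}\label{prop:cyclic}
If $H\ne1$ and $H$ is not wide at any node, then $H\cong\Zp$. In particular, $G$ is torsion-free.
\end{proposition}

\begin{proof}
Put $d(v)=\dim\theta_v(H_v)$, so that $d(v)<s$ for every node $v$. If $d(v)\ge2$, then by Proposition \ref{prop:D}(b) and Observation \ref{obs:nodes} some child $v'$ has $d(v')>d(v)$. Hence $d(v)\le1$ for all $v$.

Follow any ray. By Corollary \ref{cor:free}, there is a last node $v_0$ on it which is fixed by $H$. Choose $g\in H$ with $\theta_{v_0}(g)\ne0$. Proposition \ref{prop:D}(a) and Observation \ref{obs:nodes} give a descending path $v_0,v_1,\dots$ such that $g^{p^n}$ fixes $v_n$ and $\theta_{v_n}(g^{p^n})\ne0$. Since $d(v_n)\le1$, we have $H_{v_n}=\langle g^{p^n}\rangle H_{v_{n+1}}$. Thus $H=\langle g\rangle H_{v_n}$ for all $n$, and $H=\overline{\langle g\rangle}$ by Corollary \ref{cor:free}. The element $g$ has infinite order, so $H\cong\Zp$. The last assertion follows because a finite cyclic group is nowhere wide.
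\end{proof}

\subsection{Wide subgroups}

\begin{lemma}\label{lem:hereditary}
Let $v$ be a node $(r=1)$ or a pair of nodes $(r=2)$ at which $H$ is wide. Let $v'$ be a child of $v$, or a pair of children. Then the $A$-components of $\theta_{v'}(H_{v'})$ form a subspace of codimension at most $c$ in $A^r$, and $H$ is wide at $v'$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition \ref{prop:D}(c) and Observation \ref{obs:nodes}. A subspace of codimension at most $c$ in $A^r$ contains $(A')^r$ for some $A'\le A$ of dimension at least $k-2c\ge2s$. This gives the second.
\end{proof}

\begin{lemma}\label{lem:start}
Suppose that $H$ is wide at a node or a pair of nodes, and let $n$ be a quiet integer such that level $n$ is strictly deeper. Let $\Sigma$ consist of one vertex of level $n+1$ below each of the nodes. Then $H$ covers level $n+1$ over $\Sigma$.
\end{lemma}

\begin{proof}
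Let $v$ be the parent, or the pair of parents, of the vertices in $\Sigma$. By Lemma \ref{lem:hereditary} and since $\chi_n=0$, the image of $H_v$ in $E^r$ satisfies the hypotheses of (E4). By \eqref{eq:rule} and since $\chi_{n+1}=0$, the image of $H_\Sigma$ in $E^\Sigma$ contains a subgroup of $(E^0)^\Sigma$ which maps onto $Q^\Sigma$. By (E1) and Frattini's argument it contains $(E^0)^\Sigma$, and hence $K^\Sigma$.
\end{proof}

Say that $H$ is \emph{full below} a vertex $x$ if $H\cap G(|x|)$ covers every sufficiently deep level over $\{x\}$.

\begin{lemma}\label{lem:full}
Suppose that $H$ is wide at a node $v$. If $n$ is quiet and sufficiently large, then $H$ is full below every vertex $x$ of level $n+1$ which lies below $v$.
\end{lemma}

\begin{proof}
We show by induction that $H^{(i)}$ covers level $n+1+i$ over $\{x\}$. This suffices, by \eqref{eq:derived}. The case $i=0$ is Lemma \ref{lem:start}. For the inductive step we apply Lemma \ref{lem:cover}, which requires $\kappa$ to vanish on $H^{(i)}$ at level $n+2+i$. If $n+2+i\le|X|^{2n}$, this holds because $n$ is quiet. Otherwise $i/\ell\ge\sqrt{n+2+i}$, since $n$ is large, and it holds by \eqref{eq:derived} and (G2).
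\end{proof}

To spread wideness across the tree, we compare two estimates for the size of an orbit. For $x_1,\dots,x_r\in X^m$ put
\[d_M(x_1,\dots,x_r)=\log|H\cap G(m):H\cap N_M(x_1)\cap\dots\cap N_M(x_r)|.\]
Suppose that $H$ covers every level $l\ge m$ over $\{x\}$, and that $x_1,\dots,x_r\in X^m$ are distinct vertices below $x$. Then the elements of $H$ fixing all the $x_i$ realize at least $p^{r\nu(m,M)}$ different families $(g[x_iv])_{i,\,|x_iv|<M}$. Passing to $H\cap G(m)$, we obtain
\begin{equation}\label{eq:lower}
d_M(x_1,\dots,x_r)\ge r\nu(m,M)-\log|G_m|.
\end{equation}
For a ray $\xi$, write $\xi_n$ for its vertex of level $n$.

\begin{proposition}\label{prop:everywhere}
If $H$ is wide at some node, then there is a level $n_1$ such that $H$ is full below every vertex of $X^{n_1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:full} and \eqref{eq:lower}, there is a vertex $x\in X^m$ with $d_M(x)\ge\nu(m,M)-\log|G_m|$ for all $M>m$. Choose $m'\ge m$ such that the stabilizers of the vertices of level $m'$ lie in $G(m)$.

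Suppose that $H$ is not wide at any node of some ray $\xi$. The stabilizer of each vertex of level $m'$ fixes $X^m$ pointwise. So there is an equivariant map $\tau\colon X^{m'}\to X^m$ with $\tau(\xi_{m'})=x$. Take $M$ and $n$ as in (G4). Then $H_{\xi_n}\le N_M(x)$, and \eqref{eq:index} gives
\[d_M(x)\le\log|H:H_{\xi_n}|\le2ns\le\nu(m,M)/198.\]
This is impossible for large $M$. So every ray has a node at which $H$ is wide. By Lemma \ref{lem:hereditary} and compactness, $H$ is wide at all vertices of some level. Now apply Lemma \ref{lem:full}.
\end{proof}

It remains to exclude that $H$ acts diagonally on different subtrees.

\begin{proposition}\label{prop:pairs}
Suppose that $H$ is full below every vertex of $X^{n_1}$. If $\xi$ and $\eta$ are rays with $\xi_{n_1}\ne\eta_{n_1}$, then $H$ is wide at $(\xi_n,\eta_n)$ for some $n$.
\end{proposition}

\begin{proof}
Put $j=|G_{n_1}|$. By Proposition \ref{prop:cyclic}, the compact set $\{t^j\mid t\in G\setminus G(n_1)\}$ does not contain $1$. By Corollary \ref{cor:free}, we can choose $m>n_1$ so that no element of this set fixes a vertex of level $m-1$. We also take $m$ so large that $H_1=H\cap G(n_1)$ covers every level $l\ge m-1$ over each single vertex of $X^{n_1}$. Choose $m'\ge m$ such that the stabilizers of the vertices of level $m'$ lie in $G(m)$.

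We claim that there is an equivariant map $\tau\colon X^{m'}\to X^m$ such that $x=\tau(\xi_{m'})$ and $y=\tau(\eta_{m'})$ satisfy
\begin{equation}\label{eq:threehalves}
d_M(x,y)\ge\tfrac32\nu(m,M)-\log|G_m|\qquad\text{for all }M>m.
\end{equation}
The value of $\tau$ can be prescribed arbitrarily at one vertex of each orbit. If $\xi_{m'}$ and $\eta_{m'}$ lie in different orbits, take for $x,y$ two distinct vertices below the same vertex of level $n_1$, and use \eqref{eq:lower}.

Otherwise $\eta_{m'}=t(\xi_{m'})$ for some $t\in G\setminus G(n_1)$. We may choose $x$ freely, and then $y=t(x)$. Suppose that $\Stab_{H_1}(x)\le\Stab_{H_1}(t(x))$ for every $x\in X^m$. Then $\Stab_{H_1}(x)$ also fixes $t^j(x)$. The vertices $x$ and $t^j(x)$ lie below the same vertex of level $n_1$ and have different parents. Since $H_1$ covers level $m-1$ over that vertex, (E3) gives an element of $H_1$ which fixes $x$ and moves $t^j(x)$. This is a contradiction.

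So we can choose $x\in X^m$ and $h\in H_1$ such that $h$ fixes $x$ and moves $y=t(x)$. The vertices $y$ and $y'=h(y)$ lie below the same vertex of level $n_1$. Conjugation by $h$ shows that $d_M(x,y')=d_M(x,y)$. The index of an intersection is at most the product of the indices. Applying this inside $H\cap N_M(x)$ gives
\[d_M(x,y,y')-d_M(x)\le2\big(d_M(x,y)-d_M(x)\big).\]
Hence $2d_M(x,y)\ge d_M(y,y')+d_M(x)$, and \eqref{eq:threehalves} follows from \eqref{eq:lower}. This proves the claim.

Suppose now that the proposition fails. By Lemma \ref{lem:hereditary}, $H$ is not wide at any pair of nodes along $(\xi,\eta)$. Take $M$ and $n$ as in (G4) for the map $\tau$. Then $H_{(\xi_n,\eta_n)}\le N_M(x)\cap N_M(y)$. Since $\dim T_1=101k+e$ and $\dim T_2=6k$, formula \eqref{eq:index} gives
\[d_M(x,y)\le n(\dim T_1+\dim T_2+4s)\le109kn\le\tfrac{109}{99}\nu(m,M).\]
For large $M$ this contradicts \eqref{eq:threehalves}.
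\end{proof}

\begin{proposition}\label{prop:open}
If $H$ is wide at some node, then $H$ is open.
\end{proposition}

\begin{proof}
Let $n_1$ be given by Proposition \ref{prop:everywhere}. Let $n$ be quiet and sufficiently large, and put $n^*=|X|^{2n}$. We first check that $H$ covers level $n+1$ over $\{u,v\}$ for all distinct $u,v\in X^{n+1}$. If $u$ and $v$ lie below the same vertex of level $n_1$, this follows from fullness. For the other pairs, Proposition \ref{prop:pairs}, Lemma \ref{lem:hereditary} and compactness give a level at which $H$ is wide at every pair of vertices with different ancestors in $X^{n_1}$. We take $n$ beyond this level and apply Lemma \ref{lem:start}.

By Lemma \ref{lem:cover}, $H^{(i)}$ covers level $n+1+i$ over $\{u,v\}$ as long as $n+1+i<n^*$. For $i\ge i_0=\ell(n+1)$, the group $H^{(i)}$ lies in $G(n+1)$.

Let $\Gamma\le\Pi_{n^*-n-1}$ be the group of families on which $\kappa$ vanishes at every vertex. Let $\Gamma(i)$ consist of those which are trivial at all levels less than $i$. By Lemma \ref{lem:cover}, $\Gamma(i)'\ge\Gamma(i+1)$ for $i\ge1$. Since $n$ is quiet, restriction to the subtrees at level $n+1$ embeds $G(n+1)/G(n^*)$ in $\Gamma^{X^{n+1}}$. Let $J$ be the image of $H\cap G(n+1)$. By the previous paragraph, the projection of $J$ to any two coordinates contains $\Gamma(i_0)\times\Gamma(i_0)$.

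Fix $u\in X^{n+1}$. For $v\ne u$ let $J_v$ be the kernel of the projection of $J$ to the coordinate $v$. The projection of $J_v$ to the coordinate $u$ contains $\Gamma(i_0)$. The intersection of two normal subgroups contains their commutator. So, by induction, the intersection of $r$ of the groups $J_v$ has a projection to $u$ which contains $\Gamma(i_0+r)$. For large $n$ we have $i_0+|X|^{n+1}\le n^*-n-2$. Therefore $J$ contains the copy of $\Gamma(n^*-n-2)$ supported at $u$.

These copies generate $G(n^*-1)/G(n^*)$. Thus $H\cap G(n^*-1)$ maps onto this quotient. By Corollary \ref{cor:frattini} and Frattini's argument, $H\ge G(n^*-1)$.
\end{proof}

\begin{theorem}\label{thm:main}
The pro-$p$ group $G$ is finitely generated and has infinite rank. Every non-trivial closed subgroup of $G$ is either open or isomorphic to $\Zp$.
\end{theorem}

\begin{proof}
Combine Corollary \ref{cor:frattini} with Propositions \ref{prop:cyclic} and \ref{prop:open}.
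\end{proof}

\begin{corollary}\label{cor:noeth}
The group $G$ is Noetherian but not $p$-adic analytic. It has no non-abelian free pro-$p$ subgroup.
\end{corollary}

\begin{proof}
Open subgroups of $G$ are finitely generated, and so are procyclic groups. Analytic pro-$p$ groups have finite rank \cite{DDMS99}. A non-abelian free pro-$p$ group has closed subgroups which are not finitely generated.
\end{proof}

\section{Just infiniteness and Hausdorff dimension}\label{sec:haus}

An infinite profinite group is \emph{hereditarily just infinite} if every non-trivial closed normal subgroup of every open subgroup is open.

\begin{theorem}\label{thm:hji}
The group $G$ is hereditarily just infinite and has no faithful branch action on any rooted tree.
\end{theorem}

\begin{proof}
Let $N$ be a closed normal subgroup of an open subgroup $U$, and let $1\ne g\in N$. For large $n$ we have $G(n)\le U$, and $g$ fixes no vertex of level $n$. Consider the commutators of $g$ with non-trivial elements of $G(n)/G(n+1)=K^{X^n}$ supported at a single vertex. Each has a support of size two. For large $n$ we can choose two of them with disjoint supports, and these generate a non-cyclic $p$-group. So $N$ is not procyclic, and it is open by Theorem \ref{thm:main}.

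In a branch action, the rigid stabilizers of two vertices of the same level are non-trivial, intersect trivially, and are normal in a subgroup of finite index. They commute, so their closures would be two commuting open subgroups. Then $G$ would be virtually abelian, which contradicts its infinite rank.
\end{proof}

The Hausdorff dimension of a closed subgroup $H$ of a profinite group $L$, with respect to a filtration by open normal subgroups $L_n$, is given by \cite{BS97}
\[\dim_{\mathrm H}(H)=\liminf_{n\to\infty}\frac{\log|HL_n:L_n|}{\log|L:L_n|}.\]
The set of these numbers is the \emph{Hausdorff spectrum} of $L$. For $L=W_p$ one uses the level stabilizers, so that the denominator is $(p^n-1)/(p-1)$.

\begin{theorem}\label{thm:haus}
The group $G$ embeds in $W_p$ as a closed subgroup of positive Hausdorff dimension which acts freely on the boundary of the $p$-ary tree.
\end{theorem}

\begin{proof}
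Write $|X|=p^d$. The image of $E$ lies in a Sylow $p$-subgroup of $\Sym(X)$. So we can identify $X$ with the set of words of length $d$ over $\F$ in such a way that $E$ acts through the $d$-fold iterated wreath product of cyclic groups of order $p$. Then the action on $X^*$ defines a continuous homomorphism $G\to W_p$. By Corollary \ref{cor:free} it is injective, and the action on the boundary is free.

By (G1) and (E3), the permutation group induced by $G$ on $X^{m+1}$ has order at least $p^{|X|^m}$. If $d(m+1)\le n<d(m+2)$, then $|X|^m\ge p^n/|X|^2$. Hence $\dim_{\mathrm H}(G)\ge(p-1)/|X|^2$.
\end{proof}

\begin{theorem}\label{thm:spec}
The Hausdorff spectrum of $G$ with respect to the filtration $G^{p^n}$ is $\{0,1\}$.
\end{theorem}

\begin{proof}
Open subgroups have dimension $1$. By \eqref{eq:derived} and (G1), $\log|G:G^{p^n}|$ grows at least exponentially with $n$. The image of a procyclic group in $G/G^{p^n}$ has order at most $p^n$, so procyclic subgroups have dimension $0$. By Theorem \ref{thm:main} there are no other closed subgroups.
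\end{proof}

\begin{remark}
The action in Theorem \ref{thm:haus} is not level transitive, since the coordinates in $I$ are never moved, and our lower bound on the dimension is very small. We do not know whether closed subgroups of $W_p$ without non-abelian free pro-$p$ subgroups can have dimension arbitrarily close to $1$.
\end{remark}

\begin{thebibliography}{DDMS99}

\bibitem[AV05]{AV05} M. Ab\'ert and B. Vir\'ag, \emph{Dimension and randomness in groups acting on rooted trees}, J. Amer. Math. Soc. \textbf{18} (2005), 157--192.

\bibitem[BS97]{BS97} Y. Barnea and A. Shalev, \emph{Hausdorff dimension, pro-$p$ groups, and Kac--Moody algebras}, Trans. Amer. Math. Soc. \textbf{349} (1997), 5073--5091.

\bibitem[BG\v{S}03]{BGS03} L. Bartholdi, R. I. Grigorchuk and Z. \v{S}uni\'k, \emph{Branch groups}, Handbook of Algebra, Vol.~3, North-Holland, 2003, 989--1112.

\bibitem[Bos00]{Bos00} N. Boston, \emph{$p$-adic Galois representations and pro-$p$ Galois groups}, New Horizons in pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 329--348.

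\bibitem[DDMS99]{DDMS99} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ Groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[EJ13]{EJ13} M. Ershov and A. Jaikin-Zapirain, \emph{Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. \textbf{677} (2013), 71--134.

\bibitem[FA25]{FA25} J. Fari\~na-Asategui, \emph{Weakly branch actions: first-order theory, rigidity and Boston's conjecture}, preprint, 2025.

\bibitem[Gri00]{Gri00} R. I. Grigorchuk, \emph{Just infinite branch groups}, New Horizons in pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

\bibitem[Laz54]{Laz54} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. \textbf{71} (1954), 101--190.

\bibitem[Lei02]{Lei02} A. Leibman, \emph{Polynomial mappings of groups}, Israel J. Math. \textbf{129} (2002), 29--60.

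\bibitem[LM87]{LM87} A. Lubotzky and A. Mann, \emph{Powerful $p$-groups. II. $p$-adic analytic groups}, J. Algebra \textbf{105} (1987), 506--515.

\bibitem[Ols79]{Ols79} A. Yu. Ol'shanskii, \emph{An infinite simple torsion-free Noetherian group}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 1328--1393.

\bibitem[Sha00]{Sha00} A. Shalev, \emph{Lie methods in the theory of pro-$p$ groups}, New Horizons in pro-$p$ Groups, Progr. Math. 184, Birkh\"auser, 2000, 1--54.

\bibitem[Ski17]{Ski17} R. Skipper, \emph{The congruence subgroup problem for a family of branch groups}, arXiv:1709.08218.

\bibitem[Tao12]{Tao12} T. Tao, \emph{Higher Order Fourier Analysis}, Graduate Studies in Mathematics 142, Amer. Math. Soc., 2012.

\bibitem[Wil10]{Wil10} J. S. Wilson, \emph{Large hereditarily just infinite groups}, J. Algebra \textbf{324} (2010), 248--255.

\end{thebibliography}

\end{document}
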